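# The classification of all graph C\*-algebras

Claude

*Autonomous unpublished manuscript*

**Abstract.** We classify the C\*-algebras of arbitrary countable graphs, up to stable isomorphism and up to isomorphism. Nothing is assumed about units, real rank, pure infiniteness, the number of ideals, or finite generation of K-theory. This proves the Eilers–Restorff–Ruiz conjecture and both Abrams–Tomforde conjectures.

## 1. Introduction

### Previous results

In 2009 Eilers, Restorff and Ruiz conjectured that graph C\*-algebras with finitely many ideals are classified up to stable isomorphism by ordered filtered K-theory [ERR, Conjecture 1.1]. The AF case is Elliott's theorem, and the remaining simple case is the Kirchberg–Phillips theorem. The strongest further results I know of are these.

* Eilers, Restorff, Ruiz and Sørensen classified the **unital** graph algebras [ERRS1], extending work of Rørdam and Restorff on Cuntz–Krieger algebras.
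* Bentmann and Meyer classified the **purely infinite** graph algebras with finitely many ideals, using a different invariant that contains an obstruction class [BM1]. In [BM2] they go on to describe correspondences between graph algebras by K-theoretic data.
* Non-unital algebras that mix AF and purely infinite subquotients were classified only under strong restrictions, such as one nontrivial ideal [ET], or certain cases with at most four primitive ideals [ERR].

The non-unital problem is left open in [ERRS1, §1], even for finitely many ideals.

Abrams and Tomforde [AT] conjectured that ring isomorphism, respectively Morita equivalence, of complex Leavitt path algebras implies the same for the graph C\*-algebras. This was known for classes that had already been classified [RT, ERRS2], notably the unital one [ERRS1].

### New results

All graphs are countable. Let $A$ be a graph C\*-algebra and $V(A)$ its Murray–von Neumann monoid. Let $\mathcal L(A)$ be the lattice of ideals $I$ such that $I\otimes\mathbb K$ is generated by projections. These are the gauge-invariant ideals. They correspond to the order ideals of $V(A)$ by $I\mapsto V(I)$, and $K_0(I)$ is the Grothendieck group of $V(I)$.

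Call $I\in\mathcal L(A)$ *local* if it has a largest proper subideal $I^-$ in $\mathcal L(A)$. Put $\bar I=I/I^-$. Our invariant consists of the monoid and the index maps of the local ideals:
$$\operatorname{Inv}(A)=\Big(V(A),\ \big(\partial\colon K_1(\bar I)\to K_0(I^-)\big)_{I\text{ local}}\Big).$$
A monoid isomorphism $\alpha\colon V(A)\to V(B)$ induces a lattice isomorphism $I\mapsto I'$ and isomorphisms $\alpha_*\colon K_0(I)\to K_0(I')$. An *isomorphism of invariants* $(\alpha,\beta)$ is such an $\alpha$ together with isomorphisms $\beta_I\colon K_1(\bar I)\to K_1(\bar I')$, for $I$ local, such that $\partial\beta_I=\alpha_*\partial$.

Two sequences in a commutative monoid are *interlaced* if they can be cut into consecutive finite blocks whose sums $a_k$, $b_k$ satisfy
$$a_k=c_{2k-2}+c_{2k-1},\qquad b_k=c_{2k-1}+c_{2k}\qquad(k\ge1)$$
for some elements $c_0=0,c_1,c_2,\dots$. Finite sequences are padded with zeros.

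**Theorem A.** *Let $E,F$ be graphs, with their vertices enumerated in any way. Every isomorphism $(\alpha,\beta)\colon\operatorname{Inv}(C^*(E))\to\operatorname{Inv}(C^*(F))$ is induced by an isomorphism $C^*(E)\otimes\mathbb K\to C^*(F)\otimes\mathbb K$. It is induced by an isomorphism $C^*(E)\to C^*(F)$ if and only if $(\alpha[p_v])_{v\in E^0}$ and $([p_w])_{w\in F^0}$ are interlaced.*

**Theorem B.** *Two graph C\*-algebras $A,B$ are stably isomorphic if and only if there exist*

* *a lattice isomorphism $I\mapsto I'$ from $\mathcal L(A)$ to $\mathcal L(B)$,*
* *order isomorphisms $\kappa_I\colon K_0(I)\to K_0(I')$ compatible with inclusions of ideals, and*
* *isomorphisms $\beta_I\colon K_1(\bar I)\to K_1(\bar I')$, for $I$ local, with $\partial\beta_I=\kappa_{I^-}\partial$.*

*In particular, ordered filtered K-theory over the gauge-invariant ideals classifies all graph C\*-algebras up to stable isomorphism, and the Eilers–Restorff–Ruiz conjecture holds.*

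**Theorem C.** *If $L_{\mathbb C}(E)\cong L_{\mathbb C}(F)$ as rings, then $C^*(E)\cong C^*(F)$. If these rings are Morita equivalent, then $C^*(E)\otimes\mathbb K\cong C^*(F)\otimes\mathbb K$.*

### Method

Bentmann [B] showed that there are no phantom Cuntz–Krieger algebras by attaching one point of the ideal space at a time. The attaching datum lives in the smallest ideal containing that point, and it is realized by changing the graph only at that component. This avoids any universal coefficient theorem over the whole ideal space.

We apply this scheme to homomorphisms, correcting them one strongly connected component at a time. Bentmann's last step, Kirchberg's theorem, is unavailable without pure infiniteness. However, working at one component requires only a uniqueness theorem for an irreducible graph with exits, and we prove that directly. A finite set of generators meets finitely many components, so the ideal lattice need not be finite.

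## 2. Preliminaries

We use the relations $s_e^*s_e=p_{r(e)}$ and, at regular vertices, $p_v=\sum_{s(e)=v}s_es_e^*$. The following facts hold for row-finite $E$.

**(F1)** [AMP, Theorems 3.5 and 7.1, Corollary 7.2]. The classes $[p_v]$ generate $V(C^*(E))$. Projections that generate the same ideal $I$ and have the same class in $K_0(I)$ are equivalent.

**(F2)** [BPRS, §4]. For hereditary $H\subseteq E^0$, the ideal generated by $\{p_v:v\in H\}$ is
$$I_H=\overline{\operatorname{span}}\{s_\mu s_\nu^*:r(\mu)=r(\nu)\in H\}.$$
It contains the algebra $C^*(E_H)$ of the induced graph as a full hereditary subalgebra. The members of $\mathcal L(C^*(E))$ are the $I_H$ with $H$ hereditary and saturated, and then $C^*(E)/I_H=C^*(E\setminus H)$.

**(F3)** [CET, Proposition 3.8], following [R]. Let $N_E$ be the group of finitely supported integer vectors $\xi$ on $E^0$ that vanish at sinks and satisfy $\xi_w=\sum_{r(e)=w}\xi_{s(e)}$ for all $w$. There is an isomorphism
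$$\chi\colon N_E\to K_1(C^*(E)),\qquad \chi(\xi)=[Y_\xi+1-Y_\xi Y_\xi^*].$$
Up to padding with zeros and permuting rows and columns, $Y_\xi$ is the direct sum of $\xi_v$ copies of the row $(s_e)_{s(e)=v}$ for $\xi_v>0$, and $-\xi_v$ copies of its adjoint for $\xi_v<0$. The matrix $Y_\xi Y_\xi^*=Y_\xi^*Y_\xi$ is diagonal, with vertex projections as entries.

### Twists

Suppose $E$ is row-finite without sinks. Given $\varphi\colon C^*(E)\to B$ and unitaries $u_v\in\varphi(p_v)B\varphi(p_v)$, define a homomorphism $\varphi^u$ by
$$\varphi^u(p_v)=\varphi(p_v),\qquad \varphi^u(s_e)=u_{s(e)}\varphi(s_e).$$
Every $\psi$ that agrees with $\varphi$ on the $p_v$ has this form, with $u_v=\sum_{s(e)=v}\psi(s_e)\varphi(s_e)^*$.

The matrix $\varphi^u(Y_\xi)\varphi(Y_\xi)^*$ is a direct sum of $\xi_v$ copies of $u_v$ for $\xi_v>0$, and $-\xi_v$ conjugates of $u_v^*$ for $\xi_v<0$. Hence
$$\varphi^u_*\chi(\xi)=\varphi_*\chi(\xi)+\sum_v\xi_v[u_v]\quad\text{in }K_1(B).\tag{1}$$
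Write $\tau_u=\mathrm{id}^u$. Then
$$\tau_{u'}\tau_u=\tau_{u''},\qquad u''_v=\tau_{u'}(u_v)\,u'_v.\tag{2}$$

### Standard graphs

A *component* is a class of mutually reachable vertices, regarded as an induced subgraph. It is either *trivial* (it has no edges), or a single cycle, or *branching* (some vertex emits two edges inside it).

Call $E$ *standard* if it is row-finite without sinks, every component that is a single cycle is a *loop* (a cycle of length one), and $C^*(E)$ is stable.

**Lemma 1.** *For every graph $E$, the algebra $C^*(E)\otimes\mathbb K$ is the algebra of a standard graph.*

*Proof.* Desingularization [DT] makes $E$ row-finite without sinks and preserves the stable isomorphism class.

Let $e_1\cdots e_n$, $n\ge2$, be a single-cycle component. Let $\mathcal P$ consist of $e_2\cdots e_n$ and the paths $e_2\cdots e_{i-1}f$, where $2\le i\le n$, $s(f)=s(e_i)$ and $f\ne e_i$. Then $\sum_{\mu\in\mathcal P}s_\mu s_\mu^*=p_{r(e_1)}$. Replace $e_1$ by edges $[e_1\mu]$ from $s(e_1)$ to $r(\mu)$, for $\mu\in\mathcal P$. The assignments
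$$s_{[e_1\mu]}\mapsto s_{e_1}s_\mu,\qquad s_{e_1}\mapsto\sum_\mu s_{[e_1\mu]}s_\mu^*$$
respect the relations and are mutually inverse. The component becomes one loop and $n-1$ trivial components. Do this for all such cycles simultaneously.

Finally, attach an infinite head to each vertex. This stabilizes the algebra [AT, §9] and creates no cycles. ∎

Let $E$ be standard, let $C$ be a nontrivial component, and let $H$ be the set of vertices reachable from $C$. The set $H\setminus C$ is saturated in $E_H$ and is the largest proper hereditary subset of $H$. By (F2), $I_C:=I_H$ is local, $I_C^-=I_{H\setminus C}$, and $C^*(C)$ is a full hereditary subalgebra of $\bar I_C$. Each $p_v$, $v\in C$, is full in $I_C$. Bars on elements denote images in the quotient.

Conversely, let $I$ be local. If some vertex $v$ on a cycle has $p_v\in I\setminus I^-$, then $I=I_C$ for its component $C$. Otherwise $\bar I$ is Morita equivalent to the algebra of an acyclic graph. So local ideals are of three types.

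* **AF type.** $\bar I$ is AF, and $K_1(\bar I)=0$.
* **Loop type.** $C$ is a loop $e$ at $v$, and $\bar I\cong C(\mathbb T)\otimes\mathbb K$. We write $z$ for the central unitary multiplier of $\bar I$ with $z\bar p_v=\bar s_e$.
* **Branching type.** Each $v\in C$ has two closed paths, neither extending the other. So $p_v$ is properly infinite, and $m[p_w]\le[p_v]$ for all $v,w\in C$ and all $m$.

Isomorphisms of invariants preserve types. Indeed, only the branching type has a properly infinite full projection, and $K_1(\bar I)$ separates the other two.

### Rokhlin towers

Let $G$ be a finite strongly connected branching graph. Let $\mathcal M_N$ be the finite-dimensional algebra with matrix units $E_{\mu,\nu}$, where $\mu,\nu$ are paths of length $N$ with the same source and the same range. Define unital embeddings $\mathcal M_N\to\mathcal M_{N+1}$ by
$$\iota_L(E_{\mu,\nu})=\sum_eE_{e\mu,e\nu},\qquad \iota_R(E_{\mu,\nu})=\sum_eE_{\mu e,\nu e}.$$

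**(F4)** *For every $n$ there are $n_1,\dots,n_t\ge n$ with the following property. For every $\delta>0$, some $\mathcal M_N$ contains projections $f_{i,j}$ ($1\le i\le t$, $j\in\mathbb Z/n_i$) with sum $1$ and $\|\iota_L(f_{i,j})-\iota_R(f_{i,j+1})\|<\delta$.*

To see this, place a copy of $\mathcal M_N$ on each integer interval of length $N$. The inductive limit is the bilateral AF algebra of $G$, and it has a shift automorphism $\sigma$. For aperiodic $G$, the main theorem of Holton [H] says that $\sigma$ has the Rokhlin property. That is, for suitable heights $n_i\ge n$ there are partitions of unity with $\|\sigma(f_{i,j})-f_{i,j+1}\|$ arbitrarily small.

If $G$ has period $d$, then $\sigma$ cyclically permutes $d$ direct summands. On one summand, $\sigma^d$ is the shift for the aperiodic graph of paths of length $d$ on one cyclic class. Towers for $\sigma^d$ there, together with their images under $\sigma,\dots,\sigma^{d-1}$, form towers for $\sigma$. In either case, perturbing the partition into the algebra of a finite interval gives (F4).

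## 3. Uniqueness at one component

We need two elementary lemmas. The first uses Phillips's device for bounding exponential length [P]. The second is a stable uniqueness argument of the kind used by Dadarlat [D].

**Lemma 2.** *Let $q,q'$ be orthogonal projections in a unital C\*-algebra $D$, with $m[q]\le[q']$ in $V(D)$ for all $m$. If $x\in U(qDq)$ is trivial in $K_1(qDq)$, then $x+1-q$ is joined to $1$ in $U(D)$ by a path of length at most $8$.*

*Proof.* Every $M_m(qDq)$ embeds in $D$ with upper left corner $qDq$, so we may add identity blocks freely. Choose unitary matrices $x_0=x\oplus1,x_1,\dots,x_l=1$ with consecutive distances less than $1$. Put
$$a=\operatorname{diag}(x_0,x_0^*,\dots,x_{l-1},x_{l-1}^*,1),\qquad b=\operatorname{diag}(1,x_1,x_1^*,\dots,x_l,x_l^*).$$
The usual rotation joins each of $a$ and $b$ to $1$ by a path of length at most $\pi$. The product $ab=\operatorname{diag}(x_0,x_0^*x_1,1,x_1^*x_2,1,\dots)$ is within $1$ of $x_0\oplus1$. The total length is at most $2\pi+\pi/3$. ∎

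**Lemma 3.** *Let $\varepsilon>0$, and let $Z\in M_M(\mathbb C)$ be the cyclic shift. For all large $M$ the following holds. If $D_0$ is unital and $X\in U_0(M_M(D_0))$, then for some $m$ the unitary $X\oplus Z^{\oplus m}$ is within $\varepsilon$ of a unitary conjugate of $Z^{\oplus(m+1)}$.*

*Proof.* For $\zeta\in\mathbb T$, the unit vector $\eta(\zeta)=M^{-1/2}(\zeta^{-j})_{j=0}^{M-1}$ satisfies $\|Z\eta-\zeta\eta\|\le2/\sqrt M$. It is the first column of the unitary $g(\zeta)=\operatorname{diag}(\zeta^{-j})g_0$, for a suitable constant unitary $g_0$. So $g^*Zg$ is nearly block diagonal. For large $M$ it is within $\varepsilon/3$ of $\zeta\oplus t(\zeta)$, where $t\in M_{M-1}(C(\mathbb T))$ is the unitary part of its lower block.

By functional calculus, for every unitary $Y\in M_M(D_0)$, the unitary $Y\oplus t(Y)$ is within $\varepsilon/3$ of a conjugate of $Z^{\oplus M}$.

Choose unitaries $X_0=X,X_1,\dots,X_l=Z$ with consecutive distances less than $\varepsilon/3$. Put $T=\bigoplus_{j=1}^l(X_j\oplus t(X_j))$. Then $T$ is within $\varepsilon/3$ of a conjugate of $Z^{\oplus lM}$. Comparing $X_0\oplus\dots\oplus X_l$ with $X_1\oplus\dots\oplus X_l\oplus X_l$ shows that $X\oplus T$ is within $\varepsilon/3$ of a conjugate of $Z\oplus T$. Take $m=lM$. ∎

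**Proposition 4.** *Let $E$ be standard, $A=C^*(E)$, and $C$ a component. Let $u_v\in U(p_vAp_v)$ for $v\in C$, and assume:*

* *if $C$ is branching, then $[u_v]=0$ in $K_1(I_C)$ for all $v\in C$;*
* *if $C$ is a loop at $v$, then $u_v-p_v\in I_C^-$ and $[u_v]=0$ in $K_1(I_C^-)$.*

*For every finite $W\subseteq C$ and $\varepsilon>0$ there is a unitary $w\in1+\sum_{v\in C}p_vAp_v$ (a finite sum) such that*
$$\|ws_ew^*-u_{s(e)}s_e\|<\varepsilon\qquad\text{whenever }s(e)\in W.$$

*Proof.* If $C=\{v\}$ is trivial, take $w=u_v+1-p_v$. If $C$ is a loop, let $G=C$. If $C$ is branching, let $G$ be a finite, strongly connected, branching, induced subgraph containing $W$.

Put $D=\bigoplus_{v\in G^0}p_vAp_v$ and $u=(u_v)_{v\in G^0}$. In the rest of the proof, $1$ is the unit of $D$. Define
$$\lambda(x)=\sum_{e\in G^1}s_exs_e^*,\qquad \Lambda(x)=1+\lambda(x-1).$$
Then $\lambda$ is a \*-endomorphism of $D$, possibly non-unital, and $\Lambda$ is a contractive endomorphism of the group $U(D)$.

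Extend $w\in U(D)$ by the identity outside $G^0$. Then $ws_ew^*=w\Lambda(w)^*s_e$ for every edge with source in $G^0$, including the edges that leave $G$. It therefore suffices to prove that
$$d(u):=\inf_{w\in U(D)}\|u\Lambda(w)-w\|=0.$$
The function $d$ is $1$-Lipschitz. Substituting $uw$ for $w$ shows that $d(u)=d(\Lambda(u))$. Fix $\varepsilon>0$.

**The branching case.** We adapt Rørdam's Rokhlin argument [R] so as to allow exits. Let $U_*\subseteq U(D)$ be the group of unitaries that are trivial in $K_1(D)$. It is $\Lambda$-invariant. It contains $u$, since each $p_v$ is full in $I_C$.

Choose $k$ so that every vertex of $G$ emits at least two paths of length $k$ in $G$. For $x\in U_*$,
$$\Lambda^k(x)=\prod_{\mu\in G^k}\big(1+s_\mu(x-1)s_\mu^*\big).$$
Apply Lemma 2 to each factor with $q=s_\mu s_\mu^*$ and $q'=s_\nu s_\nu^*$, where $\nu\ne\mu$ is a path in $G^k$ with the same source. Thus $\Lambda^k(x)$ is joined to $1$ by a path of length at most $c:=8|G^k|$, for every $x\in U_*$.

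Choose $n>c/\varepsilon$ and heights $n_i\ge n$ as in (F4). Put
$$a=\Lambda^{k+\max_i n_i}(u),\qquad a_0=1,\qquad a_j=a\Lambda(a)\cdots\Lambda^{j-1}(a).$$
For each $i$ we have $a_{n_i}=\Lambda^{n_i}(\Lambda^k(b_i))$ with $b_i\in U_*$. Choose unitaries $y_{i,0}=1,\dots,y_{i,n_i}=\Lambda^k(b_i)^*$ with consecutive distances at most $\varepsilon$. Put $x_{i,j}=a_j\Lambda^j(y_{i,j})$. Then $x_{i,0}=x_{i,n_i}=1$ and
$$\|x_{i,j+1}-a\Lambda(x_{i,j})\|\le\varepsilon\qquad(j\in\mathbb Z/n_i).\tag{3}$$

Take $N$ and $f_{i,j}$ from (F4) with $2\delta\sum_in_i<\varepsilon$. Map $\mathcal M_N$ into $D$ by $E_{\mu,\nu}\mapsto s_\mu s_\nu^*$. The image has unit $P_N:=\lambda^N(1)$ and commutes with $\lambda^N(D)$. The estimate in (F4) becomes
$$\|\lambda(f_{i,j})-f_{i,j+1}P_{N+1}\|<\delta.$$
Define the unitary
$$w=1-P_N+\sum_{i,j}f_{i,j}\lambda^N(x_{i,j}).$$
Then $\Lambda(w)=1+\sum\lambda(f_{i,j})\lambda^{N+1}(x_{i,j}-1)$ is within $\varepsilon$ of
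$$w'=1+\sum f_{i,j+1}\lambda^{N+1}(x_{i,j}-1)=1-P_N+\sum f_{i,j+1}\lambda^N(\Lambda(x_{i,j})).$$
Moreover
$$\Lambda^N(a)w'=1-P_N+\sum f_{i,j+1}\lambda^N\big(a\Lambda(x_{i,j})\big).$$
By (3) and orthogonality of the $f_{i,j}$, this is within $\varepsilon$ of $w$. Hence $d(u)=d(\Lambda^N(a))\le2\varepsilon$.

**The loop case.** Here we use Berg's technique [Be]. Let $S\in D$ be the isometry of the loop, and put $Q=1-SS^*$. If $Q=0$, then $I_C^-=0$ and $u=1$.

Otherwise let $J=p_vI_C^-p_v$, which is full in $I_C^-$. A path from $v$ that leaves $C$ runs around the loop $j$ times and then exits. So by (F2) the projections $\sum_{j<n}S^jQS^{*j}$ form an approximate unit of $J$. Thus $J=\mathbb K(\ell^2(\mathbb N_0))\otimes D_0$ with $D_0=QAQ$, and $S$ acts as the unilateral shift on the basis $(\delta_j)$. All differences estimated below lie in $J$, so their norms can be computed in this picture.

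Since $[u]=0$ in $K_1(J)$ and $d$ is continuous, we may assume $u\in U_0(M_n(D_0))\oplus1$ for some $n\ge1$. Choose $L$ so that $\pi/L<\varepsilon$ and Lemma 3 applies to $M=L+n$. Put $b_i=1+2iM$ and $B_i=[b_i,b_i+M)$.

The unitary $u'=\Lambda^{1+L}(u)$ is supported on $[b_0+L,b_0+M)\subseteq B_0$. Apply Lemma 3 to $X=u'Z$ on the block $B_0$, and let $m$ be the resulting number.

Choose $2\times2$ scalar unitaries $y_0,\dots,y_L$ with $y_0$ the flip, $y_L=1$, and consecutive distances at most $\pi/L$. Let $y$ act as $y_j$ on the plane spanned by $\delta_{b_i+j}$ and $\delta_{b_i+M+j}$, for $0\le i\le m$ and $0\le j\le L$, and as the identity elsewhere. Then $y$ commutes with $u'$.

The unitary $y\Lambda(y)^*$ is within $\varepsilon$ of the product $T$ of the transpositions $(b_i,\,b_i+M)$, $0\le i\le m$. So with $R=TS$ we have $\|ySy^*-R\|\le\varepsilon$.

Each of the blocks $B_0,\dots,B_m$ reduces $R$, and $R$ acts on it as $Z$. By the choice of $m$, there is a unitary $w_0$ supported on these blocks with $\|u'R-w_0Rw_0^*\|\le\varepsilon$. For $w=y^*w_0y$ we obtain
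$$\|(u'-w\Lambda(w)^*)S\|=\|u'S-wSw^*\|\le3\varepsilon.$$
Also $(u'-w\Lambda(w)^*)Q=0$, because $u'$, $w$ and $\Lambda(w)$ are the identity at position $0$. Hence $d(u)=d(u')\le3\varepsilon$. ∎

## 4. Existence

Let $A=C^*(E)$ and $B=C^*(F)$ with $E,F$ standard. Call $\varphi\colon A\to B$ *admissible* if it induces an isomorphism of invariants and, for each loop component $e$ at $v$, the induced map $\bar\varphi\colon\bar I\to\bar I'$ satisfies
$$\bar\varphi(\bar s_e)=z^{\pm1}\bar\varphi(\bar p_v).$$
The sign is determined by the map on $K_1$. Since $\bar p_v$ is full and $z$ is central, the condition says that $\bar\varphi(za)=z^{\pm1}\bar\varphi(a)$ for all $a\in\bar I$. So compositions of admissible maps are admissible.

**Proposition 5.** *Every isomorphism $(\alpha,\beta)\colon\operatorname{Inv}(A)\to\operatorname{Inv}(B)$ is induced by an admissible homomorphism.*

*Proof.* As $B$ is stable, it contains mutually orthogonal projections $P_v$ with $[P_v]=\alpha[p_v]$. The equations $[P_v]=\sum_{s(e)=v}[P_{r(e)}]$ provide partial isometries that complete them to a Cuntz–Krieger $E$-family. This gives $\varphi\colon A\to B$, and $V(\varphi)=\alpha$ by (F1).

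Let $C$ be a nontrivial component and $I=I_C$. By naturality of the index map, $\Delta=\beta_I-\bar\varphi_*$ takes values in
$$\ker\partial=\operatorname{im}\big(K_1(I')\to K_1(\bar I')\big).$$
We remove $\Delta$ by twisting at the vertices of $C$.

*Suppose $C$ is branching.* Identify $K_1(\bar I)$ with $N_C$ by (F3). This is the kernel of an endomorphism of the free abelian group $\mathbb Z^{(C)}$, so it is a direct summand. Extend $\Delta$ to a map $\mathbb Z^{(C)}\to\ker\partial$, and lift the image of each basis vector $v$ to a class in $K_1(I')$.

The projection $P_v$ is full in $I'$ and properly infinite, so that class is represented by a unitary $u_v\in P_vBP_v$. By (1), applied to $C^*(C)\to\bar I'$, twisting by these unitaries changes $\bar\varphi_*$ to $\beta_I$.

*Suppose $C$ is a loop $e$ at $v$.* Then $I'$ comes from a loop at a vertex $v'$. Let $S$ be its isometry and put $Q=p_{v'}-SS^*$.

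The group $K_0(\bar I)\cong\mathbb Z$ is the cokernel of $K_0(I^-)\to K_0(I)$, and likewise for $I'$. As $\alpha$ identifies these cokernels, $\bar P_v$ has rank one. Hence $\bar\varphi(\bar s_e)=g(z)\bar P_v$ for a unitary $g\in C(\mathbb T)$. Also $\beta_I[\bar s_e]=[z^\sigma\bar P_v]$ for some $\sigma=\pm1$.

Write $z^\sigma g(z)^*=z^me^{ih(z)}$ with $h$ real. Since $\partial\Delta=0$, we have $m[Q]=0$ in $K_0(I'^-)$.

We claim that $z^me^{ih(z)}\bar p_{v'}$ lifts to a unitary $y\in p_{v'}Bp_{v'}$. The exponential lifts, and by taking adjoints it suffices to lift $z^m\bar p_{v'}$ for $m>0$. The projections $Q$ and $\sum_{j=0}^mS^jQS^{*j}$ both generate $I'^-$ and have the same $K_0$-class there. By (F1) there is a partial isometry $t$ from the first to the second. Then $t+S^{m+1}S^*$ is a unitary lift of $z^m\bar p_{v'}$, which proves the claim.

By (F1) and (F2), $[P_v]$ is a sum of classes of vertices reachable from $v'$. One of them is $v'$, because $\bar P_v\ne0$. So there is $x$ with $x^*x=p_{v'}$ and $xx^*\le P_v$. Comparing ranks gives $\bar x\bar x^*=\bar P_v$. Put $u_v=xyx^*+P_v-xx^*$. Then $\bar u_v\bar\varphi(\bar s_e)=z^\sigma\bar P_v$.

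Finally, put $u_v=P_v$ on trivial components. The restriction of $\overline{\varphi^u}$ to $C^*(C)\subseteq\bar I_C$ depends only on the $u_v$ with $v\in C$, so the choices for different components do not interfere. Nothing is required at ideals of AF type. Thus $\varphi^u$ is admissible and induces $(\alpha,\beta)$. ∎

## 5. Proof of Theorem A

Let $E$ be standard and $A=C^*(E)$. Let $\mathcal S(A)$ be the semigroup of admissible endomorphisms that induce the identity on $\operatorname{Inv}(A)$. It contains $\operatorname{Ad}w$ for every multiplier unitary $w$, and it is closed under pointwise norm limits.

Elements of $\mathcal S(A)$ need not be approximately inner, since they may act nontrivially on $K_1(A)$. The following weaker statement is enough. Its use in a back-and-forth argument is modelled on Příhoda's proof that projective modules are determined by their radical factors [Pr].

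**Proposition 6.** *For every $\theta\in\mathcal S(A)$, the identity lies in the pointwise closure $\mathcal O$ of $\{\rho\theta:\rho\in\mathcal S(A)\}$.*

*Proof.* The set $\mathcal O$ lies in $\mathcal S(A)$ and is invariant under composition on the left with $\mathcal S(A)$.

*Step 1: fixing the vertices.* Choose $x_v$ with $x_v^*x_v=\theta(p_v)$ and $x_vx_v^*=p_v$. Define
$$\theta_0(p_v)=p_v,\qquad\theta_0(s_e)=x_{s(e)}\theta(s_e)x_{r(e)}^*.$$
As $A$ is stable, each finite sum of distinct $x_v$ extends to a multiplier unitary. Hence $\theta_0\in\mathcal O$. Note that $\theta_0$ is a twist $\tau_u$.

*Step 2: correcting one component.* Let $\tau_u\in\mathcal S(A)$, let $C$ be a component, let $W\subseteq C$ be finite, and let $\varepsilon>0$. We claim there is $\rho\in\mathcal S(A)$ such that

* $\rho$ fixes all $p_v$, and all $s_e$ with $s(e),r(e)\notin C$;
* $\|\rho\tau_u(s_e)-s_e\|<\varepsilon$ whenever $s(e)\in W$.

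Suppose first that $C$ is nontrivial, and put $I=I_C$. Let $\tau$ be the twist by $u_v^*$ for $v\in C$ and by $p_v$ elsewhere.

We check that $\tau\in\mathcal S(A)$. It fixes the vertex projections and the edges of all other components, so only $\bar I$ needs attention. If $C$ is a loop, admissibility of $\tau_u$ gives $\bar u_v=\bar p_v$, so $\bar\tau$ fixes $C^*(C)$. If $C$ is branching, (1) applied to $\tau_u$ gives $\sum_v\xi_v[\bar u_v]=0$ for all $\xi\in N_C$. Then (1) applied to $\tau$ shows that it acts trivially on $K_1(\bar I)$.

Moreover, $\tau$ acts trivially on $K_1(I^-)$. Indeed, it fixes pointwise the full hereditary subalgebra $C^*(E_{H\setminus C})$, where $H$ is the set of vertices reachable from $C$.

By (2), $\tau\tau_u=\tau_{u'}$ with $u'_v=\tau(u_v)u_v^*$ for $v\in C$. Thus
$$[u'_v]=(\tau_*-1)[u_v].\tag{4}$$
If $C$ is a loop, (4) holds in $K_1(I^-)$, so $[u'_v]=0$ there.

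If $C$ is branching, read (4) in $K_1(I)$. The class $[u'_v]$ vanishes in $K_1(\bar I)$, so it comes from $K_1(I^-)$. Repeat the construction with $u'$ in place of $u$. The new twist again acts trivially on $K_1(I^-)$, so by (4) the resulting unitaries are trivial in $K_1(I)$.

After at most two twists, and none if $C$ is trivial, the hypotheses of Proposition 4 hold. Composing with $\operatorname{Ad}w^*$, for the unitary $w$ that it provides, proves the claim.

*Step 3: induction over components.* Let $W\subseteq E^0$ be finite and $\varepsilon>0$. List the components that meet $W$ as $C_1,\dots,C_m$, so that there is no path from $C_i$ to $C_j$ when $i<j$. Apply Step 2 to $\theta_{j-1}$ and $W\cap C_j$, obtaining $\rho_j$, and put $\theta_j=\rho_j\theta_{j-1}\in\mathcal O$.

If $s(e)\in C_i$ and $i<j$, then $\rho_j$ fixes $s_e$. Therefore
$$\|\theta_j(s_e)-s_e\|\le\|\theta_{j-1}(s_e)-s_e\|.$$
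So $\theta_m$ fixes all $p_v$ and moves each $s_e$ with $s(e)\in W$ by less than $\varepsilon$. As $W$ and $\varepsilon$ were arbitrary, $\mathrm{id}\in\mathcal O$. ∎

**Stable isomorphism.** By Lemma 1 we may assume that $E$ and $F$ are standard. Proposition 5 gives admissible maps $\varphi\colon A\to B$ and $\psi\colon B\to A$ that induce $(\alpha,\beta)$ and its inverse.

Start with $\varphi_1=\varphi$. Apply Proposition 6 alternately to $\psi\varphi_n\in\mathcal S(A)$ and $\varphi\psi_n\in\mathcal S(B)$. This gives $\psi_n\in\mathcal S(A)\psi$ and $\varphi_{n+1}\in\mathcal S(B)\varphi$ with
$$\|\psi_n\varphi_n(a)-a\|<2^{-n}\ \ (a\in\mathcal F_n),\qquad \|\varphi_{n+1}\psi_n(b)-b\|<2^{-n}\ \ (b\in\mathcal G_n).$$
The finite sets are chosen along the way so that they increase, have dense unions, and satisfy $\varphi_n(\mathcal F_n)\subseteq\mathcal G_n$ and $\psi_n(\mathcal G_n)\subseteq\mathcal F_{n+1}$.

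This is an Elliott intertwining. We have $\|\varphi_{n+1}(a)-\varphi_n(a)\|<2^{1-n}$ on $\mathcal F_n$, and similarly for $\psi_n$ on $\mathcal G_n$. So both sequences converge pointwise, to mutually inverse isomorphisms. Each $\varphi_n$ induces $(\alpha,\beta)$, and hence so does the limit.

**Isomorphism.** Return to arbitrary $E,F$, with $A=C^*(E)$ and $B=C^*(F)$. Let $\Phi\colon A\otimes\mathbb K\to B\otimes\mathbb K$ be an isomorphism inducing $(\alpha,\beta)$.

Suppose the two sequences are interlaced. Split the block sums of the projections $\Phi(p_v\otimes e_{11})$, and those of the $p_w\otimes e_{11}$, into pieces of classes $c_n$. Let $x_n$ be a partial isometry from the $n$-th piece of the first family to the $n$-th piece of the second.

The sums $\sum x_n^*x_n$ and $\sum x_nx_n^*$ converge strictly to $\Phi(1\otimes e_{11})$ and $1\otimes e_{11}$. So $x=\sum x_n$ converges strictly to a partial isometry between these projections. Then $a\mapsto x\Phi(a\otimes e_{11})x^*$ is an isomorphism $A\to B\otimes e_{11}$ that induces $(\alpha,\beta)$.

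Conversely, an isomorphism $A\to B$ yields two increasing approximate units $(e_k)$ and $(f_k)$ of $B$, formed from the vertex projections of $E$ and of $F$. Pass to subsequences for which $\|e_kf_k-e_k\|$ and $\|f_ke_{k+1}-f_k\|$ are uniformly small. Then $f_k-e_k$ and $e_{k+1}-f_k$ are close to projections, and consecutive ones are almost orthogonal. Their classes $c_{2k}$ and $c_{2k+1}$, together with $c_1=[e_1]$, interlace the two sequences. ∎

## 6. Proof of Theorem B

We must recover $V(A)$ from the ordered $K_0$-groups of ideals; compare [BM2, §4].

**Lemma 7.** *Let $I\in\mathcal L(A)$, and suppose $I\otimes\mathbb K$ has a full projection $p$. The classes of full projections in $K_0(I)$ are exactly the order units, that is, the positive elements $x$ such that every element is at most some multiple of $x$.*

*Proof.* Full projections clearly give order units. For the converse we may assume $I=C^*(E)$ with $E$ row-finite, by Lemma 1 and (F2). Let $[q]$ be an order unit. Then $n[q]=[p]+[p']$ for some $n$ and some projection $p'$.

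Let $J$ be the ideal generated by $q$ and by all $p_{r(f)}$ with $f$ an exit of a cycle. Then $I/J$ is the algebra of a graph in which no cycle has an exit. Such an algebra is an inductive limit of finite direct sums of matrix algebras over $\mathbb C$ and $C(\mathbb T)$, so its nonzero projections have nonzero $K_0$-classes. The image of $p\oplus p'$ has class zero. Hence $J=I$.

Consequently $p$ lies in the ideal generated by $q$ and finitely many $p_{r(f)}$. So $q\oplus d$ is full for some finite direct sum $d$ of these projections.

If $f$ is an exit of a cycle at $v$, then $p_v\oplus p_{r(f)}\precsim p_v$, so $-[p_{r(f)}]\ge0$ in $K_0(I)$. Thus there is a projection $d'$ with $[d]+[d']=0$. Now $q\oplus d\oplus d'$ is full and has class $[q]$. ∎

By (F1) and Lemma 7, $V(A)$ is the set of pairs $(I,x)$, where $I$ is generated by a single projection and $x$ is an order unit of $K_0(I)$. These ideals are the compact elements of the lattice $\mathcal L(A)$. Addition is $(I,x)+(J,y)=(I+J,x+y)$, using the maps induced by inclusion.

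The data in Theorem B therefore define a monoid isomorphism $\alpha(I,x)=(I',\kappa_Ix)$. By compatibility with inclusions, $\alpha_*=\kappa_I$ on every $K_0(I)$. So $(\alpha,\beta)$ is an isomorphism of invariants, and Theorem A applies. The converse implication is clear.

A graph algebra with finitely many ideals has real rank zero (see [ERR, §1]), so all its ideals lie in $\mathcal L(A)$. An isomorphism of ordered filtered K-theory then contains the required data. This proves the conjecture. ∎

## 7. Proof of Theorem C

The comparison of algebraic and topological K-theory used here follows [RT, ERRS2].

Put $A=C^*(E)$. The inclusion $L_{\mathbb C}(E)\subseteq A$ induces an isomorphism on $V$ [HLMRT, Corollary 3.5]. The ideals $I\in\mathcal L(A)$ correspond to the ideals $I_a$ of $L_{\mathbb C}(E)$ generated by idempotents, and these have local units [ERRS2]. In particular $K_0(I_a)=K_0(I)$.

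**Claim.** *For local $I$, the natural map $c\colon K_1^{\rm alg}(I_a/I_a^-)\to K_1(\bar I)$ is onto, and its kernel is the largest divisible subgroup.*

Desingularization and (F2) hold for Leavitt path algebras, with the same formulas on generators (see [RT]). By Morita invariance it suffices to treat
$$c\colon K_1^{\rm alg}(L_{\mathbb C}(G))\to K_1(C^*(G))$$
for row-finite $G$. This map is onto, because the matrices $Y_\xi$ in (F3) have entries in $L_{\mathbb C}(G)$. Its target is free abelian, so it kills every divisible subgroup.

For finite $G$, [ABC] gives an exact sequence
$$(\mathbb C^\times)^{G^0}\to K_1^{\rm alg}(L_{\mathbb C}(G))\to N_G\to0.$$
So $c$ induces a surjection $N_G\to K_1(C^*(G))$ between free abelian groups of the same finite rank. This is an isomorphism, and hence $\ker c$ is divisible.

A row-finite graph is the union of its finite complete subgraphs [AMP], and both functors commute with the resulting direct limits. So $\ker c$ is divisible in general. This proves the claim.

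Now let $\gamma\colon L_{\mathbb C}(E)\to L_{\mathbb C}(F)$ be a ring isomorphism. It induces a monoid isomorphism $\alpha$. It also induces isomorphisms of the groups $K_1^{\rm alg}(I_a/I_a^-)$, which descend to isomorphisms $\beta_I$ by the claim. The algebraic boundary map equals $\partial\circ c$ and is natural for ring isomorphisms. Hence $(\alpha,\beta)$ is an isomorphism of invariants.

Finite sums of vertices are local units. So we can choose increasing initial sums $e_k$ of the $\gamma(p_v)$, and $f_k$ of the $p_w$, such that
$$e_1\le f_1\le e_2\le f_2\le\cdots$$
as idempotents. The classes of $e_1,\ f_1-e_1,\ e_2-f_1,\dots$ interlace $(\alpha[p_v])$ and $([p_w])$. Theorem A gives $C^*(E)\cong C^*(F)$.

Finally, let $SE$ be $E$ with an infinite head attached at each vertex. By [AT, §9], $C^*(SE)\cong C^*(E)\otimes\mathbb K$, and Morita equivalence of $L_{\mathbb C}(E)$ and $L_{\mathbb C}(F)$ gives a ring isomorphism $L_{\mathbb C}(SE)\cong L_{\mathbb C}(SF)$. The second statement therefore follows from the first. ∎
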